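\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
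\DeclareMathOperator{\rank}{rank}

\title[Topological noetherianity under Toeplitz substitutions]{Topological noetherianity for polynomials under Toeplitz substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The space of degree $d$ forms in infinitely many variables is $\GL_\infty$-noetherian, by theorems of Derksen--Eggermont--Snowden ($d=3$) and Draisma (all $d$). We show that almost all of the group can be discarded. In every characteristic, the descending chain condition holds for closed subsets preserved by the commuting substitutions $x_i\mapsto x_i+sx_{i-1}$. If $d!\ne0$ in the ground field, then $d$ commuting linear vector fields suffice, and no Lie algebra of smaller dimension does. If $d!=0$, then no Lie algebra of linear vector fields suffices. The proof treats equations on forms as partial differential equations. It extends to all polynomial functors and, for tuples of forms, to all base rings with noetherian spectrum.
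\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $\bk$ of arbitrary characteristic and an integer $d\ge1$. Write $P_d(\bk^\infty)$ for the space of degree $d$ forms in $x_0,x_1,\ldots$, with infinitely many terms allowed. Given a collection of linear substitutions or linear vector fields, we call this space \textbf{noetherian} with respect to the collection if every descending chain of closed subsets preserved by it stabilizes (see \S\ref{ss:note}).

Derksen, Eggermont and Snowden \cite{DES} proved that $P_3(\bk^\infty)$ is noetherian with respect to $\GL_\infty$ in characteristic $\ne2,3$. Draisma \cite{Dr} extended this to all polynomial functors over infinite fields, and Bik, Danelon and Draisma \cite{BDD} to base rings with noetherian spectrum. There are further extensions to algebraic representations \cite{ES} and to infinite powers \cite{CDDEF,Da}. All of these theorems use a classical group of infinite rank. This suggests:

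\begin{question}
How much symmetry is needed to make $P_d(\bk^\infty)$ noetherian?
\end{question}

Very little is needed. For $s\in\bk$, consider the Toeplitz substitution
\[
(\tau_sf)(x_0,x_1,x_2,\ldots)=f(x_0,\ x_1+sx_0,\ x_2+sx_1,\ \ldots).
\]
These substitutions commute with one another.

\begin{theorem}\label{mainthm}
The space $P_d(\bk^\infty)$ is noetherian with respect to $\{\tau_s\}_{s\in\bk}$.
\end{theorem}

We can also determine exactly when a finite dimensional Lie algebra is enough, and how small it can be. For $j\ge1$, put
\[
D_j=\sum_{i\ge0}x_i\frac{\partial}{\partial x_{i+j}}.
\]
These operators commute as well.

\begin{theorem}\label{mainthm2}
\leavevmode
\begin{enumerate}
\item[(a)] If $d!\ne0$ in $\bk$, then $P_d(\bk^\infty)$ is noetherian with respect to $D_1,\ldots,D_d$.
\item[(b)] If $P_d(\bk^\infty)$ is noetherian with respect to a Lie algebra $\fg$ acting linearly on $\bk^\infty$, then $d!\ne0$ in $\bk$ and $\dim\fg\ge d$.
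\end{enumerate}
\end{theorem}

Thus in the theorem of \cite{DES} one can replace $\GL_\infty$ by three commuting vector fields. For that statement the number three is optimal, and the exclusion of characteristics $2$ and $3$ is necessary.

Every closed $\GL_\infty$-stable subset is preserved by the $\tau_s$ and the $D_j$. Indeed, an equation involves the coefficients of monomials in finitely many variables only. On such an equation, the substitution $x_i\mapsto x_i+sx_{i-j}$ acts like a unitriangular element of $\GL_\infty$, and $D_j$ acts as the coefficient of $s$. So Theorem~\ref{mainthm} contains the $\GL_\infty$-noetherianity of $P_d(\bk^\infty)$. We do not use that result in the proof.

\subsection{Overview of proof}

The starting point is to identify $\bk^\infty$ with $V=\bk[t]$, so that $x_i$ is the coefficient of $t^i$. Then $\tau_s$ comes from multiplication by $1+st$, and $D_j$ from multiplication by $t^j$. The linear functions on $P_d(V)$ form the space
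\[
W=(V^{\otimes d})^{S_d}=\bk[t_1,\ldots,t_d]^{S_d}.
\]
On $W$, the substitution $\tau_s$ acts as multiplication by $\prod_a(1+st_a)$, whose coefficients are the elementary symmetric polynomials. The operator $D_j$ acts as multiplication by the power sum $p_j=\sum_at_a^j$. Hence $W$ is a cyclic module over a finitely generated commutative algebra of symmetries.

\begin{example}\label{ex:pde}
Suppose $\bk$ has characteristic $0$. To a cubic $f$ attach the power series
\[
u(z_1,z_2,z_3)=f\big(\exp(z_1t+z_2t^2+z_3t^3)\big).
\]
The derivatives of $u$ at the origin are the values at $f$ of the functions $p_1^ap_2^bp_3^c$, and these functions form a basis of $W$. So $f\mapsto u$ identifies cubics in infinitely many variables with power series in three variables, and it turns $D_j$ into $\partial/\partial z_j$. A closed $\GL_\infty$-stable set of cubics becomes the solution set of a system of algebraic partial differential equations for $u$.
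\end{example}

We deduce noetherianity from this finiteness property of $W$ by means of a basis theorem, Theorem~\ref{thm:basis}. The main step concerns an irreducible stable subset. We linearize its equations at the generic point and observe that their leading terms form a submodule. Finitely many equations account for this submodule, and their prolongations are linear in the variables of highest order. They can therefore be used to eliminate variables on an open set. A count of transcendence degrees shows that the remaining variables satisfy only finitely many further relations. There is no induction on $d$, and the argument is the same in all characteristics.

\subsection{Differential algebra}

The Ritt--Raudenbush theorem \cite{Ra,Ko} gives the ascending chain condition for radical differential ideals in a ring of differential polynomials in characteristic $0$. Seidenberg and Kolchin treated positive characteristic; see \cite[Chapter~III]{Ko}. Once the identification above has been made, Theorem~\ref{mainthm2}(a) is a case of these classical results, so our contribution to that part is the identification. By Theorem~\ref{mainthm2}(b), linear vector fields cannot yield Theorem~\ref{mainthm} when $d!=0$. We therefore prove a basis theorem for higher derivations, and it covers both statements.

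The reduction to prime ideals and the elimination of leading variables are taken from the classical proof. Petukhov and Sierra \cite{PS} applied the Ritt--Raudenbush theorem to the symmetric algebra of the positive Witt algebra, using only a small part of the available symmetry. Le\'on S\'anchez and Sierra \cite{LS} adapted its proof to other graded Lie algebras. Burton \cite{Bu} has a basis theorem for commuting generalized Hasse--Schmidt operators in characteristic $0$. Solving for variables after inverting a derivative is also the central device of \cite{Dr}.

Our results concern radical ideals only. For the $D_j$ this restriction is needed even when $d=1$; see \cite[Remark~1.3]{LS}. We do not settle the ideal-theoretic noetherianity question for twisted commutative algebras discussed in \cite[\S1.3]{DES}.

\subsection{A result in finitely many variables}

Suppose $\bk$ has characteristic $0$. For $z\in\bk^d$, let $E_{N,n}(z)$ be the $N\times n$ Toeplitz matrix whose $(i,j)$ entry is the coefficient of $t^{i-j}$ in $\exp(z_1t+\cdots+z_dt^d)$. We regard forms in finitely many variables as points of $P_d(\bk^\infty)$.

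\begin{corollary}\label{cor:finite}
Let $Z\subset P_d(\bk^\infty)$ be closed and $\GL_\infty$-stable. There are integers $n$ and $c$ such that, for all $N$ and all $f\in P_d(\bk^N)$,
\[
f\in Z\quad\Longleftrightarrow\quad f\circ E_{N,n}(z)\in Z\ \text{ for all }z\in\{1,\ldots,cN\}^d.
\]
\end{corollary}

Membership in $Z$ is thus decided by $O(N^d)$ explicit pullbacks to a bounded number of variables, and the exponent does not depend on $Z$.

\subsection{Polynomial functors and base rings}

Theorem~\ref{mainthm} is a special case of each of the next two results. The first strengthens Draisma's theorem over $\bk$. The second strengthens the theorem of \cite{BDD} for tuples of forms.

\begin{theorem}\label{thm:functor}
Let $V$ be a finitely generated $\bk[T_1,\ldots,T_m]$-module and let $F$ be a polynomial functor. Then $F(V)^*$ is noetherian with respect to the operators $1+sT_j$, for $s\in\bk$ and $1\le j\le m$.
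\end{theorem}

\begin{theorem}\label{thm:ring}
Let $R$ be a commutative ring with noetherian spectrum. The $R$-scheme $P_{d_1}(R^\infty)\times\cdots\times P_{d_r}(R^\infty)$ is noetherian with respect to $\tau_s$, where $s$ is an indeterminate.
\end{theorem}

\subsection{Outline of paper}

Section~\ref{sec:flows} introduces flows, which include both substitutions and vector fields, and describes stable prime ideals on an open set. Section~\ref{sec:proof} contains the basis theorem and its application to substitutions. Section~\ref{sec:lie} treats Lie algebras, and proves Theorem~\ref{mainthm2} and Corollary~\ref{cor:finite}.

\subsection{Notation and terminology}\label{ss:note}

For a vector space $W$ we put $W^*=\Spec\Sym(W)$. We write $\rD^d(V)=(V^{\otimes d})^{S_d}$ and $P_d(V)=\rD^d(V)^*$. This is the space of degree $d$ forms on $V$, and it agrees with the space defined in \cite{DES} when $d!\ne0$. Polynomial functors have finite degree and take finite dimensional spaces to finite dimensional spaces. They are extended to all spaces by direct limits.

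Substitutions act on coordinate rings by algebra endomorphisms, and Lie algebras act by derivations. A closed subset is \textbf{preserved} by such an operator if its radical ideal $I$ is mapped into itself. When $s$ is an indeterminate, being preserved by $\tau_s$ means that $I$ is mapped into $I[s]$.

\section{Basic properties of flows}\label{sec:flows}

In this section $R$ is a commutative ring and $W$ is an $R$-module with an exhaustive filtration
\[
0=W_{\le-1}\subset W_{\le0}\subset W_{\le1}\subset\cdots
\]
such that each $W_n=W_{\le n}/W_{\le n-1}$ is free of finite rank. Put $\gr W=\bigoplus_nW_n$. We fix a basis of $W$ adapted to the filtration. The letter $w$ ranges over this basis, $|w|$ is the least $n$ with $w\in W_{\le n}$, and $\bar w$ is the class of $w$ in $W_{|w|}$. We put $A=\Sym_R(W)$ and $A_{\le n}=\Sym_R(W_{\le n})$, rounding $n$ down if it is not an integer. For $f\in A$ we write $df=\sum_w\partial_wf\otimes w\in A\otimes W$.

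\begin{definition}
A \textbf{flow of infinite length} is a sequence $\gamma=(\gamma_0,\gamma_1,\ldots)$ of endomorphisms of $W$ with $\gamma_0=1$ and $\gamma_i(W_{\le n})\subset W_{\le n+i}$. A \textbf{flow of length one} is a pair $(\gamma_0,\gamma_1)$ satisfying the same conditions.
\end{definition}

The map $\sum_is^i\gamma_i$ extends to an algebra homomorphism from $A$ to $A[[s]]$, or to $A[s]/(s^2)$ in the case of length one. Its coefficients extend the $\gamma_i$ to $A$, and
\[
\gamma_i(ab)=\sum_{j=0}^i\gamma_{i-j}(a)\gamma_j(b).
\]

Fix a set $\cG$ of flows. An ideal of $A$ is \textbf{stable} if it is preserved by all $\gamma_i$ with $\gamma\in\cG$. For $X\subset A$, let $[X]$ be the smallest stable ideal containing $X$, and let $\{X\}$ be the smallest radical stable ideal containing $X$. The next lemma is standard for derivations.

\begin{lemma}\label{lem:radical}
For $X,Y\subset A$ we have $\{X\}\cap\{Y\}=\{XY\}$, where $XY$ is the set of products. If all flows in $\cG$ have infinite length, then $\{X\}=\sqrt{[X]}$.
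\end{lemma}

\begin{proof}
Let $I$ be radical and stable, and let $a\in A$. The ideal $(I:a)$ is radical. To see that it is stable, suppose that $a\gamma_j(b)\in I$ for all $j<i$, where $i\ge1$. Multiplying the formula for $\gamma_i(ab)\in I$ by $a$ gives $a^2\gamma_i(b)\in I$, and so $a\gamma_i(b)\in I$.

Now take $I=\{XY\}$. The ideal $(I:X)$ is radical and stable and contains $Y$, so it contains $\{Y\}$. In the same way $(I:\{Y\})$ contains $\{X\}$. Thus $\{X\}\{Y\}\subset I$, and hence $\{X\}\cap\{Y\}\subset I$. The reverse inclusion is clear.

For the second assertion, put $J=\sqrt{[X]}$. If $a\in J$, then $\sum_is^i\gamma_i(a)$ is nilpotent in the reduced ring $(A/J)[[s]]$. So $\gamma_i(a)\in J$ for all $i$.
\end{proof}

A \textbf{word} is a composite $\theta_\bi=\gamma^1_{i_1}\cdots\gamma^r_{i_r}$ with $\gamma^1,\ldots,\gamma^r\in\cG$. Its \textbf{weight} is $|\bi|=i_1+\cdots+i_r$. For $\bj\le\bi$ we define $\theta_\bj$ using the same flows. Then
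\[
\theta_\bi(ab)=\sum_{\bj\le\bi}\theta_{\bi-\bj}(a)\theta_\bj(b),\qquad\theta_\bi(A_{\le n})\subset A_{\le n+|\bi|}.
\]

\begin{lemma}[Chain rule]\label{lem:chain}
Let $f\in A_{\le n}$ and let $\theta_\bi$ be a word of weight $m$. Then
\begin{gather}
d(\theta_\bi f)=\sum_w\sum_{\bj\le\bi}\theta_{\bi-\bj}(\partial_wf)\otimes\theta_\bj(w),\label{eq:chain1}\\
\theta_\bi f-\sum_w\sum_{\substack{\bj\le\bi\\|\bj|>m/2}}\theta_{\bi-\bj}(\partial_wf)\,\theta_\bj(w)\ \in\ A_{\le n+m/2}.\label{eq:chain2}
\end{gather}
\end{lemma}

\begin{proof}
By linearity we may take $f=w_1\cdots w_e$. Then $\theta_\bi f$ is the sum of the products $\theta_{\bj_1}(w_1)\cdots\theta_{\bj_e}(w_e)$ over all $\bj_1+\cdots+\bj_e=\bi$. Every factor lies in $W$, so differentiating gives \eqref{eq:chain1}. In each product, at most one index satisfies $|\bj_a|>m/2$. The products with such an index add up to the double sum in \eqref{eq:chain2}, and the others lie in $A_{\le n+m/2}$.
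\end{proof}

A word $\theta$ of weight $m$ induces an endomorphism $\bar\theta$ of $\gr W$ of degree $m$. Let $H\subset\End_R(\gr W)$ be the algebra spanned by these endomorphisms.

\begin{definition}
The pair $(W,\cG)$ has \textbf{finite type} if $H$ is a finitely generated commutative $R$-algebra and $\gr W$ is a finitely generated $H$-module.
\end{definition}

This property is preserved by base change. We will use generic freeness in the following form \cite{St}. Let $S$ be a domain, $S'$ a finitely generated commutative $S$-algebra, and $M$ a finitely generated $S'$-module. After a suitable non-zero element of $S$ is inverted, $M$ is a free $S$-module and $S'$ is a finitely presented $S$-algebra.

\begin{proposition}\label{prop:generic}
Suppose that $R$ is a domain with perfect fraction field and that $(W,\cG)$ has finite type. Let $\fp\subset A$ be a stable prime with $\fp\cap R=0$. There are a finite set $\Sigma\subset\fp$ and an element $h\in A\setminus\fp$ such that $\fp$ and $[\Sigma]$ generate the same ideal of $A[1/h]$. In particular, $h\fp\subset\{\Sigma\}$.
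\end{proposition}

\begin{proof}
Put $L=\Frac R$, $B=A/\fp$ and $K=\Frac B$. Let $B_n$ be the image of $A_{\le n}$ in $B$, and let $b_n$ be the transcendence degree of $\Frac B_n$ over $L$.

\emph{Step 1: leading terms.} Let $C\subset K\otimes W$ be the $K$-span of the elements $df$ with $f\in\fp$. Let $N=\gr C\subset K\otimes\gr W$, for the induced filtration. For $f\in\fp$ and $a\in A$ we have $d(af)=a\,df$ in $K\otimes W$. So every element of $C$ is a scalar multiple of some $df$ with $f\in\fp$.

Suppose that $f\in\fp$ and that $df\ne0$ in $K\otimes W$. Let $o(f)$ be the largest value of $|w|$ with $\partial_wf\notin\fp$. The leading term of $df$ is
\[
\sigma(f)=\sum_{|w|=o(f)}\partial_wf\otimes\bar w.
\]
Let $\theta$ be a word of weight $m$. Since $\fp$ is stable, the terms of \eqref{eq:chain1} with $|w|>o(f)$ vanish in $K\otimes W$. Thus $d(\theta f)$ lies in $K\otimes W_{\le o(f)+m}$, and its class in degree $o(f)+m$ is $\bar\theta\sigma(f)$. It follows that $N$ is a $K\otimes H$-submodule.

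The ring $K\otimes H$ is noetherian. We can therefore choose $f_1,\ldots,f_r\in\fp$ such that the $\sigma(f_a)$ generate $N$. Choose $n_0\ge0$ with all $f_a\in A_{\le n_0}$. Let $M$ be the quotient of $B_{n_0}\otimes\gr W$ by the $B_{n_0}\otimes H$-submodule generated by the $\sigma(f_a)$. By generic freeness there is an $h\in A_{\le n_0}\setminus\fp$ such that $M[1/h]$ is free over $S=B_{n_0}[1/h]$. Each graded piece $M_n[1/h]$ is then a finitely generated projective $S$-module, of rank
\[
c_n=\rank W_n-\dim_KN_n.
\]

\emph{Step 2: elimination.} Let $J$ be any stable ideal with $\fp\cap A_{\le n_0}\subset J\subset\fp$. For $n\ge n_0$, let $Q_n$ be the image of $A_{\le n}[1/h]$ in $(A/J)[1/h]$. Note that $Q_{n_0}=S$. We claim that for $n>3n_0$ the $Q_{n-1}$-algebra $Q_n$ is generated by the image of an $S$-linear map $M_n[1/h]\to Q_n$.

Let $f$ be one of the $f_a$, and let $\theta=\theta_\bi$ be a word of weight $m=n-o(f)$. Then $m>2n_0$, so $n_0+m/2<m\le n$. We apply \eqref{eq:chain2} to $f\in A_{\le n_0}$. The remainder and all the coefficients $\theta_{\bi-\bj}(\partial_wf)$ lie in $A_{\le n-1}$. If $|w|>o(f)$, then $\partial_wf\in\fp\cap A_{\le n_0}$, and the corresponding terms lie in $J$. Among the other terms, all lie in $A_{\le n-1}$ except those with $|w|=o(f)$ and $\bj=\bi$. Since $\theta f\in J$, we obtain
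\[
\sum_{|w|=o(f)}\partial_wf\cdot\theta(w)\ \in\ J+A_{\le n-1}.
\]
So the natural $S$-linear map $S\otimes W_n\to Q_n/Q_{n-1}$ kills every $\bar\theta\sigma(f_a)$ of degree $n$. It therefore factors through $M_n[1/h]$. This module is projective, so the resulting map lifts to $Q_n$. The sum of $Q_{n-1}$ and the image of the lift contains the image of $W_{\le n}$. This proves the claim.

\emph{Step 3: transcendence degrees.} Taking $J=\fp$ in Step~2 gives
\[
b_n-b_{n-1}\le c_n\qquad\text{for }n>3n_0.
\]
Because $L$ is perfect, the space of differentials of $\Frac B_n$ over $L$ has dimension $b_n$. In other words, the $df$ with $f\in\fp\cap A_{\le n}$ span a subspace of codimension $b_n$ in $K\otimes W_{\le n}$. This subspace lies in $C\cap(K\otimes W_{\le n})$, which has codimension $c_0+\cdots+c_n$. The integers $b_n-(c_0+\cdots+c_n)$ are thus non-negative and eventually non-increasing. Hence there is an $n_1\ge3n_0$ with
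\[
b_n-b_{n-1}=c_n\qquad\text{for }n>n_1.
\]

\emph{Step 4: no further relations.} Now take $J=[\fp\cap A_{\le n_1}]$, so that $Q_{n_1}=B_{n_1}[1/h]$. For $n>n_1$, Step~2 gives surjections
\[
Q_{n_1}\otimes_S\Sym_S\Big(\bigoplus_{n_1<i\le n}M_i[1/h]\Big)\longrightarrow Q_n\longrightarrow B_n[1/h].
\]
The ring on the left is the symmetric algebra of a projective module over a domain containing $R$, so it is also a domain containing $R$. After tensoring with $L$, the two outer rings are finitely generated domains over $L$, and they have the same dimension by Step~3. The composite is therefore injective. It follows that $Q_n\to B_n[1/h]$ is an isomorphism for all $n>n_1$, and so $J[1/h]=\fp[1/h]$.

Finally, the ideal $\fp\cap A_{\le n_1}$ is finitely generated after a non-zero element of $R$ is inverted, by generic freeness. We multiply $h$ by this element and take $\Sigma\subset\fp\cap A_{\le n_1}$ to be a finite set of generators.
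\end{proof}

\begin{remark}
The polynomial $f$ may involve variables $w$ with $|w|>o(f)$, for instance through their $p$th powers in characteristic $p$. Step~2 shows that these do not affect prolongations of large weight. This is why no separate argument is needed for inseparable equations.
\end{remark}

\section{Proof of Theorem~\ref{mainthm}}\label{sec:proof}

We first pass from prime ideals to radical ideals. The argument is the classical one; compare \cite[Chapter~0, \S9]{Ko} and \cite[\S2]{LS}.

\begin{theorem}\label{thm:basis}
Suppose that $(W,\cG)$ has finite type and that one of the following holds:
\begin{enumerate}
\item[(a)] $R$ is a perfect field;
\item[(b)] $\Spec R$ is noetherian and all flows in $\cG$ have infinite length.
\end{enumerate}
Then the radical stable ideals of $A$ satisfy the ascending chain condition.
\end{theorem}

\begin{proof}
We claim that for every stable prime $\fp$ there are a finite set $\Sigma\subset\fp$ and an element $h\notin\fp$ with $h\fp\subset\{\Sigma\}$. In case (a) this is Proposition~\ref{prop:generic}.

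In case (b), put $\fq=\fp\cap R$. Let $R'$ be $R/\fq$ if this domain has characteristic $0$, and its perfection otherwise. The ring $A'=R'\otimes_RA$ contains $A/\fq A$, and each of its elements has a power in $A/\fq A$. Thus $\fp'=\sqrt{\fp A'}$ is the unique prime of $A'$ over $\fp$, and $\fp'\cap R'=0$. It is stable by Lemma~\ref{lem:radical}. Proposition~\ref{prop:generic} gives a finite set $\Sigma'\subset\fp'$ and an $h'\notin\fp'$ with $h'\fp'\subset\{\Sigma'\}$. After replacing these elements by powers, we may assume that they come from a finite set $\Sigma\subset\fp$ and an element $h\in A\setminus\fp$. By Lemma~\ref{lem:radical} we have $\{\Sigma'\}=\sqrt{[\Sigma]A'}$. Since $A'$ is integral over $A/\fq A$, this ideal contracts to $\sqrt{[\Sigma]+\fq A}$. As $\Spec R$ is noetherian, $\fq$ is the radical of a finitely generated ideal. Adding its generators to $\Sigma$ proves the claim.

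It suffices to show that every radical stable ideal has the form $\{\Sigma\}$ with $\Sigma$ finite. Suppose not. By Zorn's lemma there is a maximal counterexample $\fp$, and it is a proper ideal. For each $a\notin\fp$, maximality gives a finite set $\Sigma_a\subset\fp$ with $\{\fp,a\}=\{\Sigma_a,a\}$. If $a,b\notin\fp$ and $ab\in\fp$, then Lemma~\ref{lem:radical} gives
\[
\fp\subset\{\Sigma_a,a\}\cap\{\Sigma_b,b\}\subset\{\Sigma_a,\Sigma_b,ab\}\subset\fp,
\]
which is impossible. So $\fp$ is prime. With $\Sigma$ and $h$ as in the claim, we get
\[
\fp=\fp\cap\{\Sigma_h,h\}\subset\{\Sigma_h,h\fp\}\subset\{\Sigma_h,\Sigma\}\subset\fp.
\]
This is again a contradiction.
\end{proof}

We now check the hypothesis for substitutions. For $\lambda=(\lambda_1,\ldots,\lambda_l)$, put $\rD^\lambda=\rD^{\lambda_1}\otimes\cdots\otimes\rD^{\lambda_l}$.

\begin{proposition}\label{prop:toeplitz}
Let $R$ be a commutative ring and let $V$ be a free $R[T_1,\ldots,T_m]$-module of finite rank, graded by total degree. Let $W$ be a finite direct sum of modules $\rD^\lambda(V)$, filtered by degree. Write the action of $1+sT_j$ on $W$ as $\sum_is^i\gamma^j_i$. Then $\gamma^1,\ldots,\gamma^m$ are flows of infinite length, and together with $W$ they form a pair of finite type.
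\end{proposition}

\begin{proof}
The module $\rD^\lambda(V)$ has a basis of orbit sums of monomials. So its graded pieces are free of finite rank, and its formation commutes with base change. We may thus take $R=\bZ$.

The tensor power $V^{\otimes e}$ is a finite module over $\bZ[T_{j,a}]$, where $T_{j,a}$ is $T_j$ acting on the $a$th factor. On $V^{\otimes e}$, the operator $\gamma^j_i$ is the $i$th elementary symmetric polynomial in $T_{j,1},\ldots,T_{j,e}$. These operators commute, $\gamma^j_i$ is homogeneous of degree $i$, and $\gamma^j_i=0$ for $i>e$. Each $T_{j,a}$ is integral over the ring that they generate.

A finite direct sum of tensor powers of $V$ is therefore a finitely generated module over a polynomial ring over $\bZ$ in finitely many of the $\gamma^j_i$, while the remaining $\gamma^j_i$ act by zero. This ring is noetherian, and $W$ is a graded submodule of such a direct sum.
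\end{proof}

\begin{proof}[Proof of Theorems~\ref{mainthm}, \ref{thm:functor} and~\ref{thm:ring}]
Theorem~\ref{thm:ring} follows from Theorem~\ref{thm:basis}(b) and Proposition~\ref{prop:toeplitz}, applied to $V=R[t]$ and $W=\bigoplus_a\rD^{d_a}(V)$.

For Theorem~\ref{thm:functor}, recall that every polynomial functor is a quotient of a finite direct sum of functors $\rD^\lambda$ \cite[\S2]{FS}. Also, $V$ is a quotient of a free module of finite rank. So $F(V)$ is an equivariant quotient of a space $W$ as in Proposition~\ref{prop:toeplitz}, and it suffices to treat $W^*$. For $a\in\Sym(W)$, the series $\sum_is^i\gamma^j_i(a)$ is a polynomial in $s$. By interpolation, an ideal preserved by $1+sT_j$ for infinitely many $s\in\bk$ is preserved by every $\gamma^j_i$. Now apply Theorem~\ref{thm:basis}.

Theorem~\ref{mainthm} is the case $V=\bk[t]$ and $F=\rD^d$.
\end{proof}

The $\tau_s$ generate only a monoid, but it is easy to obtain a group.

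\begin{corollary}
There is a commutative group of linear automorphisms of $\bk^\infty$ with respect to which $P_d(\bk^\infty)$ is noetherian for all $d$.
\end{corollary}

\begin{proof}
Choose a countably infinite set $\Lambda\subset\bk$. Let $V'$ be the localization of $V=\bk[t]$ at the elements $1+st$ with $s\in\Lambda$, and let $G$ be the group that they generate. As a vector space, $V'\cong\bk^\infty$. Let $A\subset A'$ be the coordinate rings of $P_d(V)$ and $P_d(V')$. Every element of $A'$ is carried into $A$ by some element of $G$. So a $G$-stable radical ideal $I\subset A'$ is determined by $I\cap A$. By interpolation, $I\cap A$ is preserved by all $\tau_s$, and Theorem~\ref{mainthm} applies.
\end{proof}

\begin{remark}
Finite generation of $V$ is necessary in Theorem~\ref{thm:functor} when $F=\rD^d$. A strictly increasing chain of submodules of $V$ gives a strictly decreasing chain of stable closed sets, namely the forms that vanish on these submodules.

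A single substitution $g$ is never enough for $P_d(\bk^\infty)$. If it were, then $W=\rD^d(\bk^\infty)$ would be a noetherian $\bk[g]$-module of infinite dimension, and would have a free quotient of rank one. The coordinate ring would then map onto $\bk[y_0,y_1,\ldots]$, with $gy_i=y_{i+1}$. In that ring, the radical stable ideals $(y_iy_{i+j}:i\ge0,\ 1\le j\le n)$ increase strictly with $n$.
\end{remark}

\section{A computation of the minimal dimension}\label{sec:lie}

We turn to Lie algebras. Write $U$ for the enveloping algebra of $\fg$, and $U_n$ for the span of the products of at most $n$ elements of $\fg$. When $\fg$ is finite dimensional, there is an exact criterion.

\begin{proposition}\label{prop:lie}
Let $\fg$ be a finite dimensional Lie algebra over $\bk$ and let $W$ be a $\fg$-module. Then $W^*$ is noetherian with respect to $\fg$ if and only if $W$ is finitely generated.
\end{proposition}

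\begin{proof}
Distinct submodules of $W$ generate distinct stable prime ideals of $\Sym(W)$, so the condition is necessary. Conversely, let $W_{\le0}$ be a finite dimensional generating subspace and put $W_{\le n}=U_nW_{\le0}$. Each $X\in\fg$ gives a flow $(1,X)$ of length one. The algebra $H$ is a quotient of $\gr U=\Sym(\fg)$, and $\gr W$ is generated in degree $0$. So Theorem~\ref{thm:basis}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}(a)]
We have $\rD^d(\bk[t])=\bk[t_1,\ldots,t_d]^{S_d}$, and $D_j$ acts on it as multiplication by $p_j$. Since $d!\ne0$, Newton's identities show that this ring is $\bk[p_1,\ldots,p_d]$. It is thus a cyclic module over the abelian Lie algebra spanned by $D_1,\ldots,D_d$.
\end{proof}

Theorem~\ref{mainthm2}(b) follows from Proposition~\ref{prop:lie} and the next two propositions.

\begin{proposition}
Suppose that $\bk$ has characteristic $p$ with $0<p\le d$. Then $P_d(\bk^\infty)$ is not noetherian with respect to the Lie algebra $\End(\bk^\infty)$.
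\end{proposition}

\begin{proof}
Put $V=\bk^\infty$, and let $e_0,e_1,\ldots$ be the basis dual to the $x_i$. Let $\pi_i\colon\rD^d(V)\to\rD^{d-p}(V)$ be the map that applies $x_i$ to each of the last $p$ tensor factors. Take $X\in\End(V)$ and a symmetric tensor $v$. The $p$ terms of $\pi_i(Xv)$ in which $X$ acts on one of the last $p$ factors are equal, so their sum is zero. Hence $\pi_i$ commutes with $X$.

The spaces $N_n=\bigcap_{i>n}\ker\pi_i$ therefore form an increasing chain of submodules. The chain is strict, because $e_{n+1}^{\otimes d}$ lies in $N_{n+1}$ but not in $N_n$. The $N_n$ generate a strictly increasing chain of stable prime ideals.
\end{proof}

\begin{proposition}
Let $\fg$ be a finite dimensional Lie algebra and let $V$ be an infinite dimensional $\fg$-module. If $W=\rD^d(V)$ is finitely generated, then $\dim\fg\ge d$.
\end{proposition}

\begin{proof}
Choose a finite dimensional $V_0\subset V$ such that $\rD^d(V_0)$ generates $W$, and put $V_n=U_nV_0$. Then $\rD^d(\bigcup_nV_n)=W$, so $\bigcup_nV_n=V$. If $V_n=V_{n+1}$ then $V_n=V$, which is impossible. Hence $\dim V_n\ge n+1$.

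The algebra $E=(U^{\otimes d})^{S_d}$ acts on $W$, and $U$ acts through the iterated coproduct $\Delta\colon U\to E$. Filter $V^{\otimes d}$ and $U^{\otimes d}$ by total degree. Let $W_{\le n}$ and $E_{\le n}$ be the induced filtrations on $W$ and $E$. The group $S_d$ permutes the tensor products of elements of a Poincar\'e--Birkhoff--Witt basis, so
\[
\gr E=\big(\Sym(\fg)^{\otimes d}\big)^{S_d}.
\]
By Noether's theorem on invariants of finite groups, this algebra is finitely generated and $\Sym(\fg)^{\otimes d}$ is a finite module over it. So $(\gr V)^{\otimes d}$ and its submodule $\gr W$ are finite over $\gr E$. Let $c\ge1$ bound the degrees of the generators of $\gr E$ and $\gr W$. Then $W_{\le n}\subset E_{\le c}W_{\le n-1}$ for $n>c$, and therefore
\[
W_{\le n}\subset(E_{\le c})^nW_{\le c}\qquad\text{for all }n.
\]

The space $E_{\le c}W_{\le c}$ is finite dimensional, and $W_{\le c}$ generates $W$ over $U$. So $E_{\le c}W_{\le c}\subset U_bW_{\le c}$ for some $b$. For $X\in\fg$ we have $[\Delta(X),E_{\le c}]\subset E_{\le c}$, which gives $E_{\le c}\Delta(U_m)\subset\Delta(U_m)E_{\le c}$ for all $m$. By induction, $(E_{\le c})^nW_{\le c}\subset U_{bn}W_{\le c}$. We conclude that
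\[
\rD^d(V_n)\subset W_{\le dn}\subset U_{bdn}W_{\le c}.
\]
The space on the left has dimension at least $\binom{n+d}{d}$, and the space on the right has dimension $O(n^{\dim\fg})$. Thus $\dim\fg\ge d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $\delta_j$ be the derivation of the coordinate ring induced by $D_j$. The ideal $I$ of $Z$ is stable under $\delta_1,\ldots,\delta_d$. By Theorem~\ref{mainthm2}(a), we have $I=\{\Sigma\}$ for a finite set $\Sigma$. In characteristic $0$, an ideal is stable under $\delta_j$ if and only if it is stable under the flow $(\delta_j^i/i!)_{i\ge0}$. So $I=\sqrt{[\Sigma]}$ by Lemma~\ref{lem:radical}. Choose $n,e\ge1$ such that $\Sigma$ consists of functions on $P_d(\bk^n)$ of degree at most $e$, and put $c=de$.

Regard $f\in P_d(\bk^N)$ as a form on $\bk[t]/(t^N)$. The matrix $E_{N,n}(z)$ multiplies a polynomial of degree $<n$ by $\exp(\sum_jz_jt^j)$ and reduces the result modulo $t^N$. Hence, for $\phi\in\Sigma$,
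\[
\phi\big(f\circ E_{N,n}(z)\big)=\sum_{a_1,\ldots,a_d\ge0}\frac{z_1^{a_1}\cdots z_d^{a_d}}{a_1!\cdots a_d!}\,(\delta_1^{a_1}\cdots\delta_d^{a_d}\phi)(f).
\]
The left side is a polynomial in $z$ of degree $<cN$. Suppose that $f\circ E_{N,n}(z)\in Z$ for all $z\in\{1,\ldots,cN\}^d$. Then this polynomial vanishes on the grid, and so it is zero. Thus $[\Sigma]$ vanishes at $f$, and $f\in Z$.

Conversely, invertible matrices are dense among square matrices. So if $f\in Z$, then every pullback of $f$ along a linear map $\bk^n\to\bk^N$ lies in $Z$.
\end{proof}

\end{document}
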